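\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,etoolbox}
\newcommand{\ca}{\mathcal}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\out}{\operatorname{out}}
\newcommand{\inn}{\operatorname{in}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prob}[theo]{Problem}
\newcounter{claimcount}
\newenvironment{claim}{\par\medskip\refstepcounter{claimcount}\textbf{Claim \arabic{claimcount}.}}{\par\medskip}
\AtBeginEnvironment{proof}{\setcounter{claimcount}{0}}
\newcommand{\ENDproof}{\hfill $\blacksquare$\medskip\par}

\title{Regular graphs without small edge-cuts are class 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jaeger and Swart conjectured that every cubic graph of class 2 has a small cyclic edge-cut. We prove a counterpart for larger degrees, which is best possible up to a polylogarithmic factor. There is an absolute constant $c$ such that every simple $r$-regular graph of even order $n$ is class 1, provided that every set $X$ of at most $n/2$ vertices is joined to its complement by at least $(\log_2 n)^c\min\{|X|,r\}$ edges. No edge-cut is required to have more than $r(\log_2n)^c$ edges, so the graph need be neither dense nor an expander.

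In particular, these graphs satisfy the generalized Berge-Fulkerson Conjecture. It also follows that a simple $r$-regular graph of even order is class 1 if its second largest eigenvalue is at most $r-2(\log_2n)^c$, and that only finitely many connected strongly regular graphs of even order are class 2.
\end{abstract}

{\bf Keywords:} perfect matchings, $1$-factorizations, $r$-graphs, edge-cuts, class 2 graphs, Berge-Fulkerson Conjecture, eigenvalues.

\section{Introduction}

Graphs in this paper are finite and loopless. For a set $X$ of vertices of a graph $G$, we write $\partial_G(X)$ for the set of edges between $X$ and its complement. An \emph{$r$-graph} is an $r$-regular graph with $|\partial_G(X)|\ge r$ whenever $|X|$ is odd. A regular graph is \emph{class 1} if its edge set is a disjoint union of perfect matchings, and \emph{class 2} otherwise.

The main conjectures on $r$-graphs are trivial for class 1 graphs. One of them is the generalized Berge-Fulkerson Conjecture of Seymour \cite{Sey}, which asks for $2r$ perfect matchings covering each edge twice. One could hope to reduce such conjectures to a few class 2 graphs by means of $H$-colorings. Ma, Mattiolo, Steffen and Wolf \cite{MMSW} showed that there is a unique minimal set $\ca H_r$ of connected $r$-graphs that color all connected $r$-graphs, and that it is infinite for $r\ge4$. Their results and the recent counterexamples to the Petersen Coloring Conjecture \cite{GJM,Put} show that $\ca H_3$ is infinite as well. Thus no finite list accounts for the $r$-graphs of class 2, and we ask instead what structure they have in common.

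For cubic graphs, the expected answer is a small edge-cut: Jaeger and Swart \cite{JS} conjectured that every cyclically $7$-edge-connected cubic graph is class 1. We prove that simple class 2 graphs of larger degree do have small edge-cuts. Call an $r$-regular graph $G$ \emph{$K$-expanding} if
\[
|\partial_G(X)|\ge K\min\{|X|,r\}\qquad\text{for all }X\subseteq V(G)\text{ with }|X|\le |V(G)|/2 .
\]

\begin{theo}\label{main}
There is an absolute constant $c$ such that every simple $(\log_2n)^c$-expanding regular graph of even order $n$ is class 1.
\end{theo}

Every $r$-edge-connected $r$-regular graph is $1$-expanding, and Meredith \cite{Mer} constructed simple class 2 graphs of this kind, of even order and arbitrarily large degree. So the factor $(\log_2n)^c$ cannot be omitted. The hypothesis forces $r\ge(\log_2n)^c$. Hence the theorem does not settle the conjecture of Jaeger and Swart, and it settles that of Seymour only for the graphs to which it applies.

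Earlier theorems of this kind assume that the graph is dense or expands at every scale. Csaba, K\"uhn, Lo, Osthus and Treglown \cite{CKLOT} proved that simple $r$-regular graphs of large even order $n$ are class 1 if $r\ge2\lceil n/4\rceil-1$. K\"uhn and Osthus \cite{KO} treated robust expanders of linear degree. For recent work on edge-colorings and perfect matching covers of dense graphs, see \cite{CFS,LLY}. For sparse graphs, Ferber and Jain \cite{FJ} obtained class 1 when $r$ and $n$ are large and all non-trivial eigenvalues have absolute value at most $r^{1-\varepsilon}$. In an expander as in \cite{KO} or \cite{FJ}, a set of $n/2$ vertices is left by $\Omega(rn)$ edges, while Theorem \ref{main} asks for only $r(\log_2n)^c$. In terms of eigenvalues it gives the following.

\begin{cor}\label{spectral}
A simple $r$-regular graph of even order $n$ is class 1 if its second largest eigenvalue satisfies $\lambda_2\le r-2(\log_2n)^c$.
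\end{cor}

For comparison, Brouwer and Haemers \cite{BH} guarantee $\lfloor (r-\lambda_2+1)/2\rfloor$ pairwise disjoint perfect matchings.

The outline of our proof is that of Ferber and Jain \cite{FJ}, see also Perkovi\'c and Reed \cite{PR}. We reserve a regular bipartite factor, decompose most of the other edges into regular bipartite factors, and cover what is left with the help of the reserve. The difficulty is that fluctuations which are harmless in an expander can exceed the capacity of a small edge-cut. Our main tool is Lemma \ref{bisection}. It provides a random bipartition that keeps all edge-cuts large and whose degree fluctuations are small on every edge-cut.

Section \ref{sec:bip} is devoted to bipartite factors, and Theorem \ref{main} is proved in Section \ref{sec:proof}. Section \ref{sec:final} contains the corollaries and some open problems.

\subsection{Definitions and basic results}

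Throughout, $n$ is a large even integer and $\ell=\log_2n$. Asymptotic notation refers to $n\to\infty$, and implied constants are absolute. An event holds \emph{with high probability (whp)} if it fails with probability $n^{-\omega(1)}$. Polynomially many such events hold simultaneously whp. For a function $f$ on vertices, $f(X)=\sum_{v\in X}f(v)$. The characteristic function of $X$ is $\one_X$.

By K\H{o}nig's theorem, regular bipartite graphs are class 1. In a simple $r$-regular graph we have $|\partial(X)|\ge|X|(r+1-|X|)$. Hence such a graph is $r$-edge-connected if it is $1$-expanding.

We use four standard inequalities, in which the $\xi_i$ are independent uniform signs. They are those of Bernstein, Hoeffding and Hanson-Wright (see \cite{RV}), and the matrix Khintchine inequality (see \cite[Chapter 4]{Tro}).
\begin{itemize}
\item[(P1)] A sum $W$ of independent random variables with values in $[0,a]$ satisfies $|W-\E W|\le\ell\sqrt{a\,\E W}+a\ell^2$ whp. In particular, $W\le2\E W+2a\ell^2$ whp.
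\item[(P2)] $|\sum a_i\xi_i|\le\ell(\sum a_i^2)^{1/2}$ whp.
\item[(P3)] $|\sum_{i<j}a_{ij}\xi_i\xi_j|\le\ell^2(\sum a_{ij}^2)^{1/2}$ whp.
\item[(P4)] Symmetric $N\times N$ matrices $A_i$ satisfy $\E\|\sum\xi_iA_i\|\le(2\ln(2N)\,\|\sum A_i^2\|)^{1/2}$.
\end{itemize}

The next two lemmas allow us to control all edge-cuts at once.

\begin{lem}[R\"acke \cite{Rae}]\label{tree}
Let $H$ be a connected graph with $3\le|V(H)|\le2n$. There is a laminar family $\ca C(H)$ of at most $4n$ non-empty sets of size at most $|V(H)|/2$, including all singletons, such that each vertex lies in at most $\ell^2$ members and the following holds. Every $Y\subseteq V(H)$ has a representation
\begin{equation}\label{rep}
\one_Y=\alpha_0+\sum_{C\in\ca C(H)}\alpha_C\one_C\qquad\text{with}\qquad\sum_C|\alpha_C||\partial_H(C)|\le\ell^4|\partial_H(Y)|,
\end{equation}
where $\alpha_0\in\{0,1\}$ and $\alpha_C\in\{0,\pm1\}$.
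\end{lem}

\begin{proof}
R\"acke's theorem gives a tree $T$ of height $O(\ell)$ with leaf set $V(H)$ and the following property. Let the capacity of an edge of $T$ be the size of the edge-cut of $H$ that it defines. Then all demands between leaves that can be routed in $T$ can be routed in $H$ with load $O(\ell^3)$ on each edge.

Suppress the nodes of degree 2, and root $T$ at a node each of whose branches contains at most half of the leaves. Let $\ca C(H)$ consist of the sets of leaves below the edges of $T$. A flow in $T$ from $Y$ to the other leaves has value at most $\ell^4|\partial_H(Y)|$. By the max-flow min-cut theorem, $\one_Y$ extends to a $0/1$-labeling of $T$ whose bichromatic edges have at most this total capacity. Let $\alpha_0$ be the label of the root, and let $\alpha_C$ be the change of the label down the edge above $C$.
\end{proof}

Consequently, for every seminorm $\Phi$ on $\mathbb R^{V(H)}$,
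\begin{equation}\label{transfer}
\Phi(\one_C)\le\gamma|\partial_H(C)|\ \text{ for all }C\in\ca C(H)\quad\Longrightarrow\quad\Phi(\one_Y)\le\Phi(\one)+\gamma\ell^4|\partial_H(Y)|\ \text{ for all }Y.
\end{equation}
For a list of pairs of vertices, this applies to the number of pairs separated by $Y$, with $\Phi(\one)=0$.

\begin{lem}[Karger \cite{Kar}]\label{karger}
Let $H$ be a $\lambda$-edge-connected graph of order at most $2n$, and fix $E_X\subseteq\partial_H(X)$ for each $X\subseteq V(H)$. Let $R$ contain the edges of $H$ independently, each with probability at most $p$. If $0<\gamma\le1$ and $\gamma^2p\lambda=\Omega(\ell^2)$, then whp, for all $X$, the number $|R\cap E_X|$ is within $\gamma p|\partial_H(X)|$ of its expectation.
\end{lem}

\begin{proof}
For $a\ge1$ there are $O((2n)^{2a})$ edge-cuts of size at most $a\lambda$, see \cite{Kar}. By Chernoff's bound, an edge-cut of size $a\lambda$ fails with probability at most $2\exp(-\gamma^2pa\lambda/3)$. Now take the union bound.
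\end{proof}

\section{Bipartite factors}\label{sec:bip}

A \emph{bisection} of a set $V$ is a function $\sigma\colon V\to\{\pm1\}$ with $\sigma(V)=0$.

\subsection{Random subgraphs of bipartite graphs}

Let $B$ be a bipartite graph of order at most $n$ whose sides are given by a bisection $\sigma$. Direct its edges from the positive to the negative side. Let $\out_B(X)$ and $\inn_B(X)$ count the edges leaving and entering $X$. Then
\[
\out_B(X)-\inn_B(X)=\sum_{v\in X}\sigma(v)d_B(v).
\]
Let $R\subseteq R'\subseteq E(B)$. By the integral flow theorem, there is a $d$-factor of $B$ that contains $R$ and is contained in $R'$ if
\begin{equation}\label{flow}
d\,\sigma(X)\le\out_{R'}(X)-\inn_R(X)\qquad\text{for all }X\subseteq V(B).
\end{equation}
A set $X$ is \emph{$(\rho,\gamma)$-balanced} if $|\out_B(X)-\inn_B(X)-\rho\,\sigma(X)|\le\gamma|\partial_B(X)|$.

\begin{lem}\label{factor}
Let $0<\theta,p\le1/10$. Suppose that $B$ is $\lambda$-edge-connected, all its vertex sets are $(\rho,\theta/10)$-balanced, $\theta^2p\lambda\ge\ell^2$ and $\theta p\rho\ge10$. Independently, declare each edge \emph{fixed} with probability $p$, \emph{optional} with probability $\theta p$, and unused otherwise. Then whp the fixed edges and some of the optional edges form a $d$-factor, where $d=\lfloor(1+\theta/2)p\rho\rfloor$.
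\end{lem}

\begin{proof}
Let $R$ be the set of fixed edges, and let $R'$ include the optional ones as well. Put $p'=d/\rho$, so that $(1+0.4\theta)p\le p'\le(1+0.5\theta)p$. By the hypothesis and Lemma \ref{karger}, whp all $X$ satisfy
\begin{align*}
d\,\sigma(X)&\le p'\out_B(X)-p'\inn_B(X)+0.2\,\theta p|\partial_B(X)|,\\
\out_{R'}(X)-\inn_R(X)&\ge(1+\theta)p\out_B(X)-p\inn_B(X)-0.2\,\theta p|\partial_B(X)|.
\end{align*}
Since $(1+\theta)p-p'$ and $p'-p$ are both at least $0.4\,\theta p$, we obtain \eqref{flow}.
\end{proof}

Perfect matchings require less. We call $B$ \emph{$r$-ample} if it is simple, all its degrees lie between $r/50$ and $r$, and there is a $\rho\ge r/50$ with the following property: if both $X$ and its complement have more than $r/100$ vertices, then $X$ is $(\rho,1/4)$-balanced and $|\partial_B(X)|\ge r$.

\begin{lem}\label{matching}
Let $B$ be $r$-ample, and let $R$ contain each edge independently with probability $p\ge\ell^2/(4r)$. Then whp $R$ contains a perfect matching of $B$.
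\end{lem}

\begin{proof}
In a set of at most $r/100$ vertices, each vertex has at least $r/100$ neighbors outside the set. Hence $B$ is $(r/100)$-edge-connected. We claim that $\sigma(X)>0$ implies
\[
\out_B(X)\ge|\partial_B(X)|/200\qquad\text{and}\qquad\sigma(X)\le100|\partial_B(X)|/r.
\]
If $|X|\le r/100$, this follows from the first sentence, since at least half of the vertices of $X$ are positive. If the complement of $X$ is that small, we use its negative vertices instead. Otherwise $X$ is balanced, so $\out_B(X)\ge\frac38|\partial_B(X)|$ and $\rho\,\sigma(X)\le\frac54|\partial_B(X)|$. This proves the claim.

By Lemma \ref{karger}, whp $\out_R(X)\ge p|\partial_B(X)|/400\ge\sigma(X)$ whenever $\sigma(X)>0$. This is \eqref{flow} for $d=1$ and the sets $\emptyset\subseteq R$.
\end{proof}

\subsection{Frames}

Put
\[
M=\ell^{400}\qquad\text{and}\qquad L=M^{40}.
\]
Let $G$ be a simple $r$-regular graph with vertex set $V$, where $|V|=n$. Its \emph{double cover} $\tilde G$ has two vertices $v^+,v^-$ for each $v\in V$, and two edges $u^+v^-$, $u^-v^+$ for each edge $uv$. These are the \emph{lifts} of $v$ and of $uv$. Given $\tau\colon V\to\{\pm1\}$, we write $E_0$ for the set of edges $uv$ with $\tau(u)=\tau(v)$.

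We distinguish two types of graphs. For each type we define a parameter $K$ and one or two \emph{frames}. A frame is a graph $H$ together with a projection $\pi\colon V(H)\to V$ and a function $\varepsilon\colon V(H)\to\{\pm1\}$.
\begin{itemize}
\item $G$ has \emph{type 1} if $\tilde G$ is $(M/2)$-expanding. We put $K=M$ and, by convention, $E_0=\emptyset$. The only frame is $H=\tilde G$, with $\pi(v^\pm)=v$ and $\varepsilon(v^\pm)=\pm1$.
\item $G$ has \emph{type 2} with respect to $\tau$ if $G$ is $(L/2)$-expanding, $r/\ell^4\le|E_0|\le6Mr$, and each vertex meets at most $2r/3$ edges of $E_0$. We put $K=L$. There are two frames. In both, $H=G$ and $\pi$ is the identity, and $\varepsilon$ is $\tau$ or $-\tau$. Each edge is its own lift.
\end{itemize}
In either case $H$ is simple, $r$-regular and $(K/2)$-expanding, so $r\ge K/2$. For $Y\subseteq V(H)$ let $g_Y(v)=|Y\cap\pi^{-1}(v)|$. Then
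\begin{equation}\label{levels}
|\partial_G(\{g_Y\ge1\})|+|\partial_G(\{g_Y\ge2\})|=\sum_{uv\in E(G)}|g_Y(u)-g_Y(v)|\le|\partial_H(Y)|.
\end{equation}
This holds for $H\in\{G,\tilde G\}$ without any assumption on expansion.

\begin{lem}\label{dichotomy}
If $G$ is $L$-expanding and $\tilde G$ is not $M$-expanding, then there is a $\tau$ such that $|E_0|\le5Mr$ and each vertex meets at most $r/2$ edges of $E_0$.
\end{lem}

\begin{proof}
Take $Y\subseteq V(\tilde G)$ with $|Y|\le n$ and $|\partial_{\tilde G}(Y)|<M\min\{|Y|,r\}$. Since $\tilde G$ is simple and $r\ge L$, we have $|Y|>r/2$. An edge-cut of $G$ with fewer than $Mr$ edges has a side with at most $r/2$ vertices, and hence with at most $2M$ vertices. By \eqref{levels}, this applies to $P=\{g_Y\ge1\}$. As $|P|>r/4$, we get $|P|\ge n-2M$. As $|Y|\le n$, at most $2M$ vertices have $g_Y=2$.

Let $\tau(v)=1$ if and only if $v^+\in Y$. If both ends of an edge of $E_0$ have $g_Y=1$, then its lifts lie in $\partial_{\tilde G}(Y)$. Hence $|E_0|\le Mr+4Mr$. A function $\tau$ that minimizes $|E_0|$ has both required properties.
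\end{proof}

\subsection{Random bisections}

Let $G$ have type 1 or 2, and put
\[
\theta=K^{-1/20}\qquad\text{and}\qquad\beta=\lceil K^{1/3}\rceil.
\]
Note that $\theta\le\ell^{-20}$, and that $\theta=M^{-2}$ for type 2.

For a bisection $\sigma$ of $V$, let $B_\sigma$ be the spanning subgraph of $G$ formed by the edges $uv$ with $\sigma(u)\ne\sigma(v)$. For a vertex $u$ of a frame, we abbreviate $\sigma(\pi(u))$ to $\sigma(u)$. The \emph{sample} of the frame is
\[
S=\{u\in V(H):\varepsilon(u)\sigma(u)=1\}.
\]
Since $\pi$ is injective on $S$, we also regard $S$ as a subset of $V$. For type 1 we have $S=V$ and $B_\sigma=H[S]$. For type 2 the two samples partition $V$, we have $B_\sigma[S]=H[S]-E_0$, and the edges of $B_\sigma$ between the samples are those in $E_0$.

Two ideas in the next proof come from elsewhere. Adding to the Laplacian a quadratic form that is controlled only on characteristic functions is due to Anari and Oveis Gharan \cite{AO}. Decoupling by a random partition follows Bourgain and Tzafriri \cite{BT}.

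\begin{lem}\label{bisection}
There is a random bisection $\sigma$ of $V$ such that each edge of $G$ lies in $B=B_\sigma$ with probability $1/2+o(\theta)$, and the following always hold.
\begin{itemize}
\item[(i)] Up to $o(r)$, the graph $B$ contains half of the edges at each vertex, and half of the edges of $E_0$ at each vertex. For type 2, up to $o(|E_0|)$, it contains half of the edges inside each of $\tau^{-1}(1)$ and $\tau^{-1}(-1)$.
\item[(ii)] For each frame and each $X\subseteq S$, there is a $Y\subseteq V(H)$ with $Y\cap S=X$ and $|\partial_H(Y)|\le400|\partial_{B[S]}(X)|$.
\item[(iii)] $B$ is $(r/\ell^5)$-edge-connected, and all its vertex sets are $(r/2,\theta/10)$-balanced.
\end{itemize}
\end{lem}

\begin{proof}
Order $V$ so that the members of $\ca C(G)$ are intervals. Split $V$ into intervals of even sizes between $2\beta$ and $4\beta$, called blocks. Independently, partition each block into \emph{pairs} uniformly at random. Give the two vertices of each pair $P$ opposite signs, according to an independent uniform sign $\xi_P$. Each edge lies in $B$ with probability $1/2+O(1/\beta)$. We show that (i)--(iii) hold with probability $1-o(\theta)$. The lemma then follows by conditioning on them.

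Fix a frame, and write $\partial$ for $\partial_H$. Every edge-cut of $G$ has at least $r/2$ edges, and every member of $\ca C(G)$ separates at most $4\beta$ pairs. So \eqref{transfer} and \eqref{levels} give
\begin{equation}\label{pairs}
\sum_{\text{pairs }\{v,v'\}}|g_Y(v)-g_Y(v')|\le8\beta\ell^4|\partial(Y)|/r\qquad\text{for all }Y\subseteq V(H).
\end{equation}

Call an edge of $H$ \emph{tied} if its ends project to a pair. Each vertex meets at most one tied edge. Let $E'$ be a fixed set of at most $N$ edges of $H$, where $N\ge r/\ell^4$. Note that $\sqrt N\ge\beta\ell^2$. An edge is tied with probability at most $1/\beta$, and a block contributes at most $4\beta$ tied edges. By (P1), whp $E'$ contains $O(N/\beta)$ tied edges. Any two pairs are joined by at most $8$ edges of $H$. So by (P3), for fixed coefficients with $|c_e|\le2$, whp
\begin{equation}\label{quad}
\sum_{uw\in E'}c_{uw}\sigma(u)\sigma(w)=O(N/\beta+\ell^2\sqrt N)=O(N/\beta).
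\end{equation}
This yields (i). With $c_{uw}=\varepsilon(u)\varepsilon(w)$, it also shows that whp each vertex of $H$ has at least $r/3$ neighbors in $S$. Moreover, by \eqref{transfer}, whp every edge-cut $\partial(Y)$ contains only $O(\ell^4|\partial(Y)|/\beta)$ tied edges.

Let $T=V(H)\setminus S$. For $Y\subseteq V(H)$ and $A,A'\in\{S,T\}$, let $p_Y(A,A')$ be $1/r$ times the number of triples $(u,w,w')$ such that
\[
u\in A,\qquad w\in N_H(u)\cap A',\qquad w'\in N_H(u)\cap S,\qquad\one_Y(w)\ne\one_Y(w').
\]

\begin{claim}\label{paths}
With probability $1-o(\theta)$, we have $|p_Y(S,A')-p_Y(T,A')|\le|\partial(Y)|/100$ for all $Y$ and both choices of $A'$.
\end{claim}

\emph{Proof of Claim \ref{paths}.}
For a real vector $\alpha=(\alpha_C)_{C\in\ca C(H)}$ put $f=\sum\alpha_C\one_C$. Consider the following quadratic forms in $\alpha$:
\[
\ca E=\sum_{uw\in E(H)}(f(u)-f(w))^2+\ell^{-4}\sum_C\alpha_C^2|\partial(C)|,\qquad
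Q_u=\frac1r\sum_{w,w'\in N_H(u)}(f(w)-f(w'))^2.
\]
The form $\ca E$ is positive definite. For each real $x$ we have $Q_u\le2\sum_{w\in N_H(u)}(f(w)-x)^2$. The choice $x=f(u)$ gives $\sum_uQ_u\le4\ca E$. The choice $x=0$ and the Cauchy-Schwarz inequality give
\[
Q_u\le2\ell^2\sum_C\alpha_C^2|N_H(u)\cap C|\le4\ell^6\ca E/K,
\]
since $|N_H(u)\cap C|\le\min\{|C|,r\}\le2|\partial(C)|/K$. We represent forms by symmetric matrices in a basis in which $\ca E$ is the identity.

Condition on the pairs, and define
\[
W=\frac1r\sum\varepsilon(u)\sigma(u)(f(w)-f(w'))^2,
\]
where the sum is over all $u\in V(H)$, $w\in N_H(u)\cap A'$ and $w'\in N_H(u)\cap S$ such that neither $uw$ nor $uw'$ is tied. Let $I$ be a uniformly random set of pairs. Say that a term survives if the pair of $u$ is in $I$ and the pairs of $w$ and $w'$ are not. This has probability $1/8$ or $1/4$. Let $W_I$ be the sum of the surviving terms, each divided by this probability. Then $W=\E_IW_I$.

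Fix $I$ and the signs of the pairs outside $I$. Then $W_I=\sum_{P\in I}\xi_PA_P$ with fixed matrices $A_P$. They satisfy $-Q_P\preceq A_P\preceq Q_P$, where $Q_P=8\sum_{\pi(u)\in P}Q_u$. Hence $A_P=Q_P^{1/2}RQ_P^{1/2}$ for some symmetric $R$ with $\|R\|\le1$, and so $A_P^2\preceq\|Q_P\|Q_P$. It follows that $\|\sum A_P^2\|=O(\ell^6/K)$. By (P4) and convexity, $\E\|W\|=O(\ell^4/\sqrt K)$. By Markov's inequality, $\|W\|\le1/1000$ with probability $1-o(\theta)$.

Given $Y$, take $\alpha$ from \eqref{rep}. Then $\ca E(\alpha)\le2|\partial(Y)|$, so $|W(\alpha)|\le|\partial(Y)|/500$. Now $W(\alpha)$ equals $p_Y(S,A')-p_Y(T,A')$, except for the triples with a tied edge. In such a triple, either the tied edge or the other edge lies in $\partial(Y)$. So these triples contribute $O(\ell^4/\beta+1/r)|\partial(Y)|=o(|\partial(Y)|)$.
\ENDproof

\begin{claim}\label{dom}
The properties obtained so far imply (ii).
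\end{claim}

\emph{Proof of Claim \ref{dom}.}
Extend $X$ to $Y$ by putting each vertex of $T$ on a side that contains at least half of its neighbors in $S$. Let $c_j$ be the number of edges of $\partial(Y)$ with $j$ ends in $T$. Each $u\in T$ has at least $r/6$ neighbors in $S$ on its own side. Hence
\[
c_1\le6p_Y(T,S)\qquad\text{and}\qquad c_2\le3p_Y(T,T).
\]
In each counted triple, $uw$ or $uw'$ lies in $\partial(Y)$. Hence
\[
p_Y(S,S)\le4c_0\qquad\text{and}\qquad p_Y(S,T)\le c_1+2c_0.
\]
By Claim \ref{paths}, $c_1\le24c_0+0.06|\partial(Y)|$ and $c_2\le78c_0+0.21|\partial(Y)|$. Therefore $|\partial(Y)|\le200c_0$.

If $c_0\ge2|E_0|$, then $|\partial_{B[S]}(X)|\ge c_0/2$ and we are done. Otherwise $G$ has type 2 and $|\partial(Y)|=O(Mr)$. Then $Y$ or its complement has at most $r/100$ vertices. By complementing, we may assume $|X|\le r/100$. By (i), the minimum degree of $B[S]$ is at least $r/6-o(r)$. Thus $|\partial_{B[S]}(X)|\ge r|X|/10\ge|\partial(X)|/10$, and $X$ itself can serve as $Y$.
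\ENDproof

It remains to prove (iii). By (ii), each $B[S]$ is $(r/400)$-edge-connected. For type 2, the two samples are joined by at least $|E_0|/3$ edges of $B$, by (i). So the edge-connectivity $\lambda$ of $B$ is at least $r/\ell^5$, and $|E_0|=O(M\lambda)$.

Put $b(v)=\sigma(v)(d_B(v)-r/2)=-\frac12\sum_{w\in N_G(v)}\sigma(w)$. We have to show that $|b(X)|\le\theta|\partial_B(X)|/10$ for all $X$. For $C\subseteq V(H)$ let $h(v)=\sum_{\pi(w)=v}|N_H(w)\cap C|$. Since $\one_S=(1+\varepsilon\sigma)/2$,
\begin{equation}\label{bC}
-4b(C\cap S)=\sum_{v\in V}\sigma(v)h(v)+\sum_{u\in C}\ \sum_{w\in N_H(u)}\varepsilon(u)\sigma(u)\sigma(w).
\end{equation}

Let $C\in\ca C(H)$. Then $0\le h\le4|\partial(C)|/K$ and $\sum_v|h(v)-rg_C(v)|\le2|\partial(C)|$. Together with \eqref{pairs}, this gives
\[
\sum_{\text{pairs }\{v,v'\}}(h(v)-h(v'))^2=O(\beta\ell^4/K)\,|\partial(C)|^2.
\]
By (P2), the first sum in \eqref{bC} is whp $O(\ell^3|\partial(C)|/\beta)$.

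In the second sum, the two terms of an edge inside $C$ cancel unless the edge lies in $E_0$. At most $|\partial(C)|$ edges of $E_0$ lie inside $C$. This follows from simplicity if $|C|\le r/2$, and from expansion otherwise. By \eqref{quad}, the second sum is whp $O(|\partial(C)|/\beta)$.

Now \eqref{transfer} and (ii) give
\[
|b(X)|\le|b(S)|+O(\ell^7/\beta)\,|\partial_{B[S]}(X)|\qquad\text{for all }X\subseteq S.
\]
For type 1 we have $b(S)=b(V)=0$. For type 2, apply \eqref{bC} with $C=V$. The first sum vanishes, so by \eqref{quad}, whp $|b(S)|=O(|E_0|/\beta)=O(M\lambda/\beta)=o(\theta\lambda)$. Adding over the frames, we get $|b(X)|=o(\theta)|\partial_B(X)|$ for all non-empty proper subsets $X$ of $V$. Since $b(V)=0$, this proves (iii).
\end{proof}

\section{Decomposition into perfect matchings}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ satisfy the hypothesis and have degree $r$. We may assume $n\ge4$ and $r\ge1$. Then $\ell^c\le r<n$. By choosing $c\ge16000$ large enough, we ensure that $n$ is large and that $G$ is $L$-expanding. Put $t=\lceil r/\ell^2\rceil$.

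If $\tilde G$ is $M$-expanding, then $G$ has type 1, and we put $k=0$. Otherwise take $\tau$ from Lemma \ref{dichotomy}. Let $V_1=\tau^{-1}(1)$ and $V_2=\tau^{-1}(-1)$, where we may assume $|V_1|-|V_2|=2k\ge0$. For an edge set $F$, define
\[
\nu(F)=|F\cap E(G[V_1])|-|F\cap E(G[V_2])|.
\]
Every $j$-factor $F$ has $\nu(F)=jk$. In particular $rk\le|E_0|$, so $k\le5M$.

Suppose first that $|E_0|<r/\ell^3$. Then $k=0$, and $E_0$ splits into at most $t$ matchings $F_i$, each with one edge in $V_1$ and one in $V_2$. Each graph $G-E_0-V(F_i)$ is $r$-ample with $\rho=r$. Indeed, its minimum degree is $r-o(r)$, it lacks at most $5r$ edges of $G$, and the relevant edge-cuts of $G$ have at least $Lr/100$ edges. Distribute the edges of $G-E_0$ at random among $t$ classes. By Lemma \ref{matching}, whp the $i$-th class extends $F_i$ to a perfect matching of $G$. Deleting these disjoint perfect matchings leaves a regular bipartite graph, so $G$ is class 1.

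Hence we may assume that $G$ has type 1, or that it has type 2 with $|E_0|\ge r/\ell^3$. In both cases its frames are $K$-expanding. We begin by reserving a bipartite factor.

\begin{claim}\label{reserve}
There are a bisection $\sigma$ satisfying Lemma \ref{bisection}(i) and a $d$-factor $B_0$ of $B_\sigma$, where $d=(1/20+o(1))r$, with the following properties.
\begin{itemize}
\item[(a)] For each frame and each $X\subseteq S$, there is a $Y$ with $Y\cap S=X$ and $|\partial_H(Y)|\le8000|\partial_{B_0[S]}(X)|$.
\item[(b)] $G'=G-E(B_0)$ has the same type as $G$.
\item[(c)] For type 2, let $J_j=E(B_0[V_j])$. Then $|J_1|\ge|E_0|/50$, and each vertex meets at most $0.51d$ edges of $J_1\cup J_2$.
\end{itemize}
\end{claim}

\emph{Proof of Claim \ref{reserve}.}
Fix an outcome $\sigma$ of Lemma \ref{bisection}, and apply Lemma \ref{factor} to $B_\sigma$ with $p=1/10$. By Lemma \ref{karger}, whp at least a twentieth of each edge-cut of $B_\sigma[S]$ is fixed. This gives (a). Statement (c) follows from Lemma \ref{bisection}(i) and (P1), because $V_1$ contains at least half of $E_0$ and each vertex meets at most $r/2$ edges of $E_0$.

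Split $E(H)$ into at most two sets, each containing one lift of every edge of $G$. Within each set, the random choices are independent. Applying Lemma \ref{karger} to both sets shows that whp the lifts of $B_0$ form at most half of each edge-cut of $H$. Also, whp $B_0$ contains at most half of $E_0$. This gives (b).
\ENDproof

From now on, samples refer to this $\sigma$. Next we remove almost all of $G'$.

\begin{claim}\label{bulk}
$G'$ decomposes into regular bipartite factors and a $z$-factor $Z$ such that, for all $Y\subseteq V(H)$, the lifts of $Z$ contain $O(\theta)|\partial_H(Y)|$ edges of $\partial_H(Y)$. Moreover, $|E(Z)\cap E_0|=O(\theta|E_0|)$, and the set $D=E(Z)\setminus E(B_\sigma)$ has at least $\theta rn/20$ edges.
\end{claim}

\emph{Proof of Claim \ref{bulk}.}
Apply Lemma \ref{bisection} to $G'$ independently $m=\lceil K^{1/8}\rceil$ times, and let $B_1,\dots,B_m$ be the resulting bipartite subgraphs of $G'$. Since $\theta\sqrt m\ge\ell^5$, by (P1) we can fix an outcome in which each edge of $G'$ lies in $(1/2\pm\theta/10)m$ of them.

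Put $p=2(1-2\theta)/m$. Independently, let each edge choose at most one of the following alternatives. For each $j$ such that $B_j$ contains the edge, it is fixed in $B_j$ with probability $p$ and optional in $B_j$ with probability $\theta p$. The total probability is at most $1-\theta/2$, and the edge is fixed somewhere with probability at least $1-3\theta$.

Lemma \ref{factor} applies to each $B_j$, and whp it gives $m$ edge-disjoint regular bipartite factors. The remainder $Z$ contains no fixed edge. So the upper bounds follow from Lemma \ref{karger}, applied to the lifts as above, and from (P1). Further, $Z$ contains every edge of $G'$ that chose no alternative, and $G'$ has $(1/4+o(1))rn$ edges outside $B_\sigma$. So (P1) gives the lower bound.
\ENDproof

In particular, $z=O(\theta r)$, and $|\partial_Z(X)|=O(\theta)|\partial_G(X)|$ for all $X\subseteq V$. It suffices to cover $D$ by pairwise disjoint perfect matchings of $B_0\cup Z$, since deleting them leaves a regular subgraph of $B_\sigma$.

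For a frame and a set $U\subseteq V$, define seminorms on $\mathbb R^{V(H)}$ by
\[
\varphi_u(f)=\min_{x\in\mathbb R}\sum_{w\in N_H(u)}|f(w)-x|,\qquad
\Phi_U(f)=\sum_{u\in U\cap S}\varphi_u(f)+\Big|\sum_{u\in U\cap S}\sigma(u)f(N_H(u))\Big|.
\]
Thus $\varphi_u(\one_Y)$ is the smaller of the numbers of neighbors of $u$ inside and outside $Y$. The two terms of $\Phi_U$ measure how much the deletion of $U$ affects the size and the balance of an edge-cut. Note that $\Phi_{U\cup U'}\le\Phi_U+\Phi_{U'}$ for disjoint $U$ and $U'$, and that
\begin{equation}\label{single}
\Phi_U(\one_C)\le2|U||\partial_H(C)|/K\qquad\text{for all }C\in\ca C(H).
\end{equation}

\begin{claim}\label{partial}
There are at most $2t$ pairwise disjoint matchings $F_i\subseteq D\cup(E(B_0)\cap E_0)$ that cover $D$ and have the following property. For each frame, $U_i=V(F_i)$ satisfies $\sigma(S\setminus U_i)=0$ and $\Phi_{U_i}(\one_C)\le|\partial_H(C)|/\ell^5$ for all $C\in\ca C(H)$.
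\end{claim}

\emph{Proof of Claim \ref{partial}.}
Each edge of $D$ has two positive or two negative ends. Both kinds are equally numerous, since $Z$ is regular and $\sigma(V)=0$. Choose an end $v_e$ of each $e\in D$, and put $\kappa(X)=\sum_{e\in D:\,v_e\in X}\sigma(v_e)$. Counting the ends of edges of $Z$ and of $B_0$ in $X$, we find
\[
|2\kappa(X)-z\,\sigma(X)|\le|\partial_Z(X)|\qquad\text{and}\qquad d\,|\sigma(X)|\le|\partial_{B_0}(X)|.
\]
Hence $|\kappa(X)|=O(\theta)|\partial_G(X)|$.

We partition $D$ into \emph{couples}, each consisting of a positive and a negative edge. Process the members $X$ of $\ca C(G)\cup\{V\}$ in order of increasing size. For each $X$, form as many couples as possible from the uncoupled edges $e$ with $v_e\in X$. Then $X$ separates $v_e$ from $v_{e'}$ for exactly $|\kappa(X)|$ couples $\{e,e'\}$. By \eqref{transfer} and \eqref{levels},
\begin{equation}\label{couples}
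\sum_{\text{couples }\{e,e'\}}|g_Y(v_e)-g_Y(v_{e'})|=O(\theta\ell^4)|\partial_H(Y)|\qquad\text{for all }Y\subseteq V(H).
\end{equation}

For type 1, all couples are \emph{ordinary}. For type 2, we set some couples aside. A \emph{hub} is a vertex that meets at least $|E_0|/\ell^3$ edges of $E_0$; there are at most $2\ell^3$ hubs. An edge of $D$ is \emph{critical} if it lies in $E_0$ or meets a hub. The number of critical edges is $O(\theta|E_0|+\ell^3z)=O(r/M)$, which is both $o(t)$ and $o(|D|)$. Whenever a couple has two critical edges, exchange one of them with the edge of the same sign in a couple without critical edges. Each couple that now has a critical edge has exactly one, and we make it a matching $F_i$ of its own. The remaining couples are unchanged, and we call them ordinary.

Let $\{e,e'\}$ be an ordinary couple, and let $C\in\ca C(H)$. Since $e\notin E_0$, the sum of $\one_C$ over the ends of $e$ in $S$ differs from $g_C(v_e)$ by at most the number of lifts of $e$ in $\partial_H(C)$. The same holds for $e'$. Moreover, both $\varphi_u(\one_C)$ and $|\one_C(N_H(u))-r\one_C(u)|$ are at most the number of edges of $\partial_H(C)$ at $u$. Each vertex lies in at most $z$ couples. So Claim \ref{bulk} and \eqref{couples} give
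\[
\sum_{\text{ordinary }\{e,e'\}}\Phi_{V(\{e,e'\})}(\one_C)=O(z+r\theta+r\theta\ell^4)|\partial_H(C)|=O(r\theta\ell^4)|\partial_H(C)|.
\]

Give each ordinary couple a random list that contains each of $t$ new indices independently with probability $q=\ell^2/t$. A couple shares a vertex with at most $4z$ other couples, and $zq=o(1)$. So each index has probability at least $q/2$ of appearing in its list and in none of theirs. Whp every ordinary couple has such an index $i$, and we put the couple into $F_i$. Then every $F_i$ is a matching.

For each new index $i$, apply (P1) and \eqref{single} to all couples whose lists contain $i$. Whp
\begin{equation}\label{Phi}
\Phi_{U_i}(\one_C)=O(qr\theta\ell^4+\ell^2/K)|\partial_H(C)|\le|\partial_H(C)|/\ell^6\qquad\text{for all }C\in\ca C(H).
\end{equation}
For the couples set aside, the last bound follows from \eqref{single}. As $\sigma(U_i)=0$ for all $i$, this proves the claim for type 1.

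For type 2, we extend the matchings one at a time by unused edges of $J_1\cup J_2$, so that $\nu(F_i)=k$. At most $o(|E_0|)$ edges of $E_0$ meet a vertex of $U_i$ that is not a hub. This is immediate for a single couple. For the other matchings it holds whp by (P1), since the expected number is $O(qz|E_0|)$ and each couple contributes at most $4|E_0|/\ell^3$. Initially $\nu_i=\nu(F_i)$ lies in $\{0,\pm1\}$. Only a critical edge can meet a hub, so $U_i$ contains at most $1+\nu_i$ hubs of $V_1$ and at most $1-\nu_i$ hubs of $V_2$.

If $k=0$, then $|J_1|=|J_2|\ge|E_0|/50$, and only the $O(\theta|E_0|)$ matchings with $\nu_i\neq0$ need an edge. The edge is needed on a side where $U_i$ has no hub, so one is available.

If $k\ge1$, then $|J_1|\ge dk$, and we need $k-\nu_i$ edges of $J_1$. Altogether we use at most $2t(k+1)=o(dk)$ edges. By Claim \ref{reserve}(c), at least $(0.99k-0.51(1+\nu_i))d$ unused edges of $J_1$ avoid $U_i$. By Vizing's theorem, they contain a matching of size at least
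\[
\frac{0.99k-0.51(1+\nu_i)}{0.52}>k-\nu_i-1,
\]
which suffices.

Each $U_i$ has gained $O(M)$ vertices. By \eqref{single} and \eqref{Phi}, the required bound on $\Phi_{U_i}$ holds. Finally, $\sigma(U_i)=0=\sigma(V)$ and $\tau(U_i)=2k=\tau(V)$. Since $\sigma\one_S=(\sigma\pm\tau)/2$, we get $\sigma(S\setminus U_i)=0$ for both samples.
\ENDproof

\begin{claim}\label{ample}
For each frame and each $U=U_i$, the graph $B'=B_0[S\setminus U]$ is $r$-ample.
\end{claim}

\emph{Proof of Claim \ref{ample}.}
The sides of $B'$ have equal size by Claim \ref{partial}. The minimum degree of $B_0[S]$ is at least $0.49d$. Applying the bound on $\Phi_U$ to singletons shows that each vertex has at most $r/\ell^5$ neighbors in $U\cap S$. So the minimum degree of $B'$ is at least $r/50$.

Suppose that $X\subseteq V(B')$ and its complement both have more than $r/100$ vertices. Among the sets $X'\subseteq S$ with $X'\setminus U=X$, choose one that minimizes $|\partial_{B_0[S]}(X')|$. Let $Y$ be given by Claim \ref{reserve}(a) for $X'$, and put $y=|\partial_H(Y)|$. Then $y\ge Kr/100$, and hence $|E_0|=o(y)$. Since $\Phi_U(\one)=r|\sigma(S)|=rk\le|E_0|$, Claim \ref{partial} and \eqref{transfer} give $\Phi_U(\one_Y)=o(y)$.

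By the choice of $X'$, each $u\in U\cap S$ has at least half of its neighbors in $B_0[S]$ on its own side. This has two consequences. First, $u$ meets at most $\varphi_u(\one_Y)$ edges of $\partial_{B_0[S]}(X')$. So $\partial_{B_0[S]}(X')$ and $\partial_{B'}(X)$ differ in $o(y)$ edges, and
\[
|\partial_{B'}(X)|\ge y/9000\ge r.
\]
Second, $u$ has at least $d/5$ neighbors in $H$ on its own side of $Y$. Therefore $|r\one_Y(u)-\one_Y(N_H(u))|=O(\varphi_u(\one_Y))$, and so
\[
r\,|\sigma(X'\cap U)|=O(\Phi_U(\one_Y))=o(y).
\]
The degrees of $B_0[S]$ fall short of $d$ by at most $2|E_0|$ in total. Thus
\begin{align*}
\out_{B'}(X)-\inn_{B'}(X)&=\out_{B_0[S]}(X')-\inn_{B_0[S]}(X')+o(y)\\
&=d\,\sigma(X')+o(y)=d\,\sigma(X)+o(y).
\end{align*}
Hence $X$ is $(d,1/4)$-balanced in $B'$.
\ENDproof

Distribute the edges of $B_0-E_0$ independently and uniformly among $2t$ classes, using a different class $R_i$ for each $F_i$. By Claim \ref{ample} and Lemma \ref{matching}, whp $R_i$ contains a perfect matching of $B_0[S\setminus U_i]$ for every $i$ and every sample $S$. The samples partition $V$, so these matchings extend $F_i$ to a perfect matching of $B_0\cup Z$. The resulting perfect matchings are pairwise disjoint and cover $D$.

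We have decomposed $G$ into perfect matchings and regular bipartite factors. By K\H{o}nig's theorem, $G$ is class 1.
\end{proof}

\section{Concluding remarks}\label{sec:final}

\subsection{Edge-cuts and eigenvalues}

Theorem \ref{main} can be read as a statement on the structure of class 2 graphs.

\begin{cor}
Let $G$ be a simple $r$-graph of order $n$ and class 2, and let $K=(\log_2n)^c$. Then $G$ has an edge-cut with fewer than $Kr$ edges and more than $r-K$ vertices on each side.
\end{cor}

\begin{proof}
Take $X$ with $|X|\le n/2$ and $|\partial_G(X)|<K\min\{|X|,r\}$. Since $|\partial_G(X)|\ge|X|(r+1-|X|)$, we have $|X|>r-K$.
\end{proof}

This applies to every simple counterexample to the generalized Berge-Fulkerson Conjecture. It also applies to every simple member of $\ca H_r$, since these are class 2 by the characterization in \cite{MMSW}.

\begin{proof}[Proof of Corollary \ref{spectral}]
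For $|X|\le n/2$ we have the standard bound
\[
|\partial_G(X)|\ge(r-\lambda_2)|X|(1-|X|/n)\ge(\log_2n)^c|X|.
\]
So Theorem \ref{main} applies.
\end{proof}

Cioab\u{a}, Guo and Haemers \cite{CGH} conjectured that the Petersen graph is the only connected strongly regular graph of even order that is class 2. We confirm this for all large orders.

\begin{cor}
Every connected strongly regular graph of sufficiently large even order is class 1.
\end{cor}

\begin{proof}
We may assume that the graph is not complete. It has diameter 2, so $r\ge\sqrt{n-1}$. It contains an induced path on three vertices, so its least eigenvalue satisfies $\lambda_n\le-\sqrt2$. Moreover $\lambda_2|\lambda_n|=r-\mu\le r$, where $\mu$ is the number of common neighbors of two non-adjacent vertices. Hence $\lambda_2\le r/\sqrt2$, and Corollary \ref{spectral} applies.
\end{proof}

\subsection{Open problems}

Logarithms enter our proof through Lemma \ref{tree} and the concentration inequalities. We know of no example showing that the order of the graph has to play a role.

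\begin{prob}
Is there an absolute constant $K$ such that every simple $K$-expanding regular graph of even order is class 1?
\end{prob}

Meredith's graphs have non-trivial odd edge-cuts of size exactly $r$. One may ask whether edge-cuts of about this size are the only obstruction when the degree is large.

\begin{prob}
Let $\delta>0$. Is there a constant $c_\delta$ such that a simple $r$-graph of order $n$ with $r\ge(\log_2n)^{c_\delta}$ is class 1 whenever $|\partial(X)|\ge(1+\delta)r$ for all odd sets $X$ with $1<|X|<n-1$?
\end{prob}

\end{document}
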